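# The directed landscape and the Busemann process in a non-integrable last-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar last-passage percolation in which a path collects the marks of a Poisson process and pays its kinetic energy. This is the variational problem behind the Burgers equation with Poisson forcing. No exact formula or explicit invariant measure is known for it. For every bounded distribution of positive marks, we prove that the passage times converge to the directed landscape and that the Busemann functions converge, jointly over directions, to the stationary horizon. In particular, the fluctuation exponents are $1/3$ and $2/3$, the passage times have Tracy–Widom limits, and the Busemann functions satisfy the invariance principle conjectured by Bakhtin, Cator, and Khanin. There is no small parameter. An integration by parts expresses the correlations of a Busemann function through one variable attached to the coalescence point of two geodesics. The main step shows that this variable forgets the macroscopic environment. An exchange argument then identifies the limit.

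## 1. Introduction

### 1.1. Busemann functions in solvable models

In planar last-passage percolation (LPP), a Busemann function is the limiting difference of the passage times from two points to a target that recedes in a fixed direction. Since the work of Newman [Ne] and Hoffman [Ho], these functions have been a principal tool for studying infinite geodesics. They also control fluctuations. For exponential weights their increments along a line are independent, and this leads to the Kardar–Parisi–Zhang (KPZ) exponents [BCS].

The exponential model is now understood jointly over directions. Fan and Seppäläinen [FS] found the joint law on a line. Bates, Emrah, Martin, Seppäläinen, and Sorensen [BEMSS] realized it on any finite set of edges through a finite inhomogeneous LPP. Its diffusive limit is the stationary horizon [Bu], which is the law of the Busemann process of the directed landscape [DOV, BuSS].

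These limits are expected to be universal. Their derivations, however, rest on the Burke property or on exact formulas, and neither is available for general weights.

### 1.2. Models without explicit invariant measures

Published convergence theorems for the directed landscape concern solvable models and perturbative regimes around them; see [DV] and the account in [DZ]. For general lattice weights, differentiability of the shape function was obtained only recently [JRS]. For rotationally invariant first-passage percolation, Basu, Sidoravicius, and Sly proved concentration and scaling relations [BSS1] and improved the variance bound [BSS2], without identifying the exponents.

We consider the Poissonian model of Bakhtin, Cator, and Khanin [BCK], with general marks. They constructed its Busemann functions and coalescing geodesics. They also conjectured a central limit theorem and an invariance principle for the Busemann function, the exponents $1/3$ and $2/3$, and universality of the limit laws. These questions belong to the wider program in [BK]. We prove the invariance principle and identify the scaling limit with that of exponential LPP. Thus the finite construction of [BEMSS] also describes, in the scaling limit, the Busemann process of this model.

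### 1.3. Coalescence points and integration by parts

The proof has three ingredients.

- An integration by parts turns the central limit theorem into a question about the point where two geodesics coalesce. The use of Stein's method with spatial translations is inspired by Gu and Quastel's proof of Brownian invariance for the KPZ equation [GQ].
- A ratio limit theorem holds at the coalescence point. This is the main step, and it is in the spirit of Kesten's incipient infinite cluster [Ke]. We prove it before knowing the exponents. To do so we adapt the record scales of [BSS1] and arguments of Alexander [Al] and Newman and Piza [NP]. The BK inequality was applied to disjoint geodesics in [BHS].
- Brownian invariance identifies the limit. We exchange thin time slabs, as Dauvergne and Zhang do [DZ], and finish with their characterization theorem. Comparison in equilibrium goes back to Quastel and Sarkar [QS]. One computation is a version of the generating function identity of [Ra, EJS].

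### 1.4. Organization of the paper

Section 2 states the results and sketches the proof. Section 3 gives estimates at an unknown fluctuation scale. Sections 4 and 5 study the coalescence point. Section 6 proves the central limit theorem and finds the exponents. Section 7 identifies the limit.

### 1.5. Notation and conventions

Points are written $(x,t)$, with time second. For a path $\gamma$, put $\|\gamma\|=\sup|\gamma|$ and $\operatorname{ran}\gamma=\sup\gamma-\inf\gamma$. Let $\|X\|_\psi=\inf\{a:\mathbf E e^{|X|/a}\le2\}$. Constants $c,C$ may change from line to line and never depend on the scale. Brownian motions are two-sided and have variance $2$ unless stated otherwise. Random functions *converge* if they can be coupled to converge almost surely, uniformly on compact sets.

We use the Mecke formula and the Harris inequality for Poisson processes [LP]. We also use the BK inequality [vdB]: the probability that increasing events are witnessed by disjoint sets of Poisson points is at most the product of their probabilities.

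## 2. Main results

### 2.1. Last-passage times and geodesics

Let $\nu$ be a nonzero finite measure on $(0,1]$. Let $\Pi$ be a Poisson process of points $(x,t)$ with marks $\omega$, of intensity $dx\,dt\,\nu(d\omega)$. Any bounded positive marks reduce to this case by rescaling. The weight of an absolutely continuous path $\gamma:[s,t]\to\mathbb R$ is

$$A(\gamma)=\sum_{(x,u,\omega)\in\Pi:\ s<u\le t,\ \gamma(u)=x}\omega-\int_s^t\dot\gamma^2-g(t-s).\tag{2.1}$$

The integral is the *energy*, and $g$ is a centering constant. Let $L(x,s;y,t)$ be the largest weight of a path from $(x,s)$ to $(y,t)$. Put

$$\hat L(x,s;y,t)=L(x,s;y,t)+\frac{(y-x)^2}{t-s},\qquad X_t=L(0,0;0,t),$$

$$H_N^\lambda(x,s)=\max_y\,[L(x,s;y,N)+2\lambda y],\qquad H=H^0_N.$$

Maximizers are *geodesics*. Those for $H$ are *geodesics to the line*.

Let $n(\gamma)$ count the Poisson points on $\gamma$. Summing over chains of points with the Mecke formula gives, for paths of duration $t$ from the origin,

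$$\mathbf P\Big\{\sup_\gamma\Big[n(\gamma)-\tfrac12\int\dot\gamma^2\Big]\ge u\Big\}\le e^{-u}\sum_{k\ge u}\frac{(Ct^{3/2})^k}{\Gamma(1+3k/2)}\le Ce^{Ct-u}.\tag{2.2}$$

By superadditivity we may therefore fix $g$ so that $\mathbf EX_t/t\to0$. Then $\mathbf EX_t\le0$.

We use some elementary facts, as in [BCK]. Geodesics exist and are polygons with vertices in $\Pi$. They are a.s. unique when each endpoint is fixed, is a Poisson point, or is free on a fixed line, because distinct chains have distinct weights. Splicing crossing paths shows that unique geodesics are ordered by their endpoints. It also gives the *quadrangle inequality*: $L(x',s;y,t)-L(x,s;y,t)$ is nondecreasing in $y$ when $x<x'$.

For continuous piecewise linear $\varphi$, the shear $(x,t)\mapsto(x+\varphi(t),t)$ preserves the law of $\Pi$. Applied to both $\Pi$ and $\gamma$, it changes the weight by

$$-2\int\dot\varphi\dot\gamma-\int\dot\varphi^2.\tag{2.3}$$

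In particular, $\hat L(x,s;y,t)$ has the law of $X_{t-s}$.

If $\gamma$ is a concatenation of geodesics through $p_0,\dots,p_k$, then

$$A(\gamma)-L(p_0;p_k)=\sum_i\hat L(p_{i-1};p_i)-\hat L(p_0;p_k)-\mathcal X.\tag{2.4}$$

Here the *excess* $\mathcal X$ is the energy of the difference between the polygon $p_0\cdots p_k$ and its chord. It is at least the squared maximal deviation divided by the duration. Cutting an arbitrary path at its maximum and minimum gives

$$A(\gamma)\le3\sup_{p,q\in\gamma}|\hat L(p;q)|-\frac{(\operatorname{ran}\gamma)^2}{t-s}.\tag{2.5}$$

### 2.2. Convergence of the passage times and the Busemann process

Let $\mathcal L$ be the directed landscape [DOV].

**Theorem 2.1 (Directed landscape limit).** *For every $\nu$ there is $\chi\in(0,\infty)$ such that*

$$L_n(x,s;y,t)=\chi^{-2/3}n^{-1/3}L\big(\chi^{1/3}n^{2/3}x,\,ns;\ \chi^{1/3}n^{2/3}y,\,nt\big)$$

*converges to $\mathcal L$ on $\{s<t\}$ as $n\to\infty$.*

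For fixed $\lambda$, almost surely $\mathcal L(x,0;y_t,t)-\mathcal L(0,0;y_t,t)$ has the same limit $\mathcal B^\lambda(x)$ along all sequences with $t\to\infty$ and $y_t/t\to\lambda$. The joint law of these limits is the stationary horizon [RV, BuSS].

**Theorem 2.2 (Universality of the Busemann process).** *For each $\lambda$, the limit*

$$B^\lambda(x)=\lim_{N\to\infty}[H_N^\lambda(x,0)-H_N^\lambda(0,0)]$$

*exists in probability, uniformly on compact sets. For any $\lambda_1,\dots,\lambda_d$, the functions*

$$x\mapsto\chi^{-2/3}n^{-1/3}B^{\lambda_p\chi^{1/3}n^{-1/3}}(\chi^{1/3}n^{2/3}x),\qquad 1\le p\le d,$$

*converge to $\mathcal B^{\lambda_1},\dots,\mathcal B^{\lambda_d}$, jointly with $L_n\to\mathcal L$. For each fixed $\lambda$, the function $R^{-1/2}(B^\lambda(Rx)-2\lambda Rx)$ converges to a Brownian motion of variance $2\chi$ as $R\to\infty$.*

**Corollary 2.3.** *After division by $\chi^{2/3}n^{1/3}$, the variables $X_n$ and $H_n^0(0,0)$ converge, with all moments, to $\mathrm{TW}_{\mathrm{GUE}}$ and $2^{-2/3}\mathrm{TW}_{\mathrm{GOE}}$. If $\gamma_n$ is the geodesic for $X_n$, then $\chi^{-1/3}n^{-2/3}\gamma_n(n\,\cdot)$ converges to the directed geodesic.*

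**Remark 2.4 (The Burgers equation).** The model of [BCK] is the case $\nu=\sqrt2\,\delta_1$, after rescaling space and reversing time and sign. By their pullback attraction theorem, the functions $B^\lambda$ are the potentials of their stationary solutions.

**Remark 2.5 (Scope).** The constant $\chi$ is the limiting mean of the variable $K$ below. We have no closed formula for it. The proof uses the shears (2.3), so it does not cover general weights on $\mathbb Z^2$.

### 2.3. Proof sketch

Let $\gamma,\gamma'$ be the geodesics from $(x,0)$ and $(x',0)$ to the line at time $N$, where $x<x'$. If they meet, their first common point $m=(x_m,t_m)$ is a Poisson point, and they agree afterwards. Otherwise put $t_m=\infty$. Let $v,v'$ be their velocities just before $m$. Let $e,e'$ be the amounts by which $H(x,0)$ and $H(x',0)$ decrease when $m$ is deleted. Define

$$K=2|v-v'|\min(e,e'),\qquad D=H(x',0)-H(x,0),\tag{2.6}$$

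with $K=0$ if $t_m=\infty$. By uniqueness, $K>0$ a.s. when $t_m<\infty$.

Integration by parts gives, roughly,

$$\mathbf E[F\,\partial_xH(x,0)]=\sum_k\operatorname{sgn}(x_k-x)\,\mathbf E[K(x,x_k)\,\partial_kF]$$

for functions $F$ of the values $H(x_k,0)$. If $K$ were constant, this would be Stein's equation for Brownian motion. So we must show that $K$ is asymptotically independent of $F$.

Reveal $D$ and the environment outside a shrinking box around $m$. At many scales, the box has a positive conditional chance of containing three short paths of very large weight, which we call gates. The geodesics enter through different gates and leave through the third. Then $K$ does not depend on the outside.

The difficulty is that, given $D$, the two routes must be exactly tied. A shear moves their difference at a controlled speed, and so gives matching bounds on the density of the tie. Martingale convergence then forces the conditional law of $K$ to be asymptotically deterministic.

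## 3. Fluctuations at an unknown scale

For $j\ge0$, define

$$\ell_j=3^j,\qquad q_j=\sup_{t\le\ell_j}\|X_t\|_\psi,\qquad\sigma_j=\max_{i\le j}3^{(j-i)/20}q_i,\qquad w_j=\sqrt{\ell_j\sigma_j}.$$

In the *units of scale $j$*, time, space, and weight are divided by $\ell_j$, $w_j$, and $\sigma_j$. This preserves the form of the energy. Call $j$ a *record* if $\sigma_j=q_j$. Call $j\ge1$ *good* if $\sigma_i\le3^{-(j-i)/10}\sigma_j$ for all $i\le j$. Good scales are records.

### 3.1. Uniform bounds

**Lemma 3.1.** *In the units of scale $j$, there is $\xi\ge0$, determined by $\Pi$ at times in $[0,1]$, with $\|\xi\|_\psi\le C$ and*

$$|\hat L(x,s;y,t)|\le\big((t-s)\vee\ell_j^{-1}\big)^{1/40}\big(\xi+C\log(2+|x|+|y|)\big)\tag{3.1}$$

*for all $x,y$ and $0\le s<t\le1$. Moreover, for $k\ge1$,*

$$\mathbf E\exp\Big(c\sup_\gamma\Big[A(\gamma)+\frac{(\operatorname{ran}\gamma)^2}{4k}\Big]\Big)\le C^k,\tag{3.2}$$

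*where $\gamma$ starts in the spatial interval $[0,1]$ and runs over any time interval in $[0,k]$.*

*Proof.* For fixed endpoints, $\|\hat L\|_\psi\le C((t-s)\vee\ell_j^{-1})^{1/20}$. A *grid pair of level $i$* consists of two points of $2^{-i}\mathbb Z^2$ with times in $[-1,2]$ and time difference in $[2^{-i},2^{4-i}\wedge1]$. There are $O(2^{3i})$ such pairs over two given unit spatial intervals. A union bound gives (3.1) for all grid pairs with $2^i\le\ell_j$.

At finer levels we use two bounds in the original units. The first is $X_t\ge-gt$. The second, from (2.2), is $\mathbf P\{X_t\ge u\}\le Ce^{-u}(t\wedge1)^u$ for $t\le16$. Since $\sigma_j\ge c\ell_j^{1/20}$, a union bound covers these levels too.

For arbitrary endpoints, approximate the chord by a polygon. Its vertices are grid points of level $i$ at time distance of order $2^{-i}$ from either end, for $\ell_j^{-1}\lesssim2^{-i}\lesssim t-s$. The first and last sides have duration $O(\ell_j^{-1})$. The others are grid pairs, and each contributes $O(2^{-i})$ to the excess. Summing in (2.4) gives the lower bound on $\hat L$.

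If $t-s\le1/10$, prolong the chord at both ends to a grid pair of comparable duration. Then (2.4) and the lower bound for the two prolongations give the upper bound. For longer durations, cut the geodesic into ten pieces. The excess absorbs the logarithms of the intermediate positions. Take the smallest $\xi$ that works.

For (3.2), let $\xi_{i,n}$ be the translate of $\xi$ to the time interval $[i,i+1]$ and position $n\in\mathbb Z$. Suppose the piece $\gamma_i$ in that interval starts in $[n_i,n_i+1]$. By (2.5), $A(\gamma_i)+\frac12(\operatorname{ran}\gamma_i)^2\le3\xi_{i,n_i}+C$. Hence the bracket in (3.2) is at most

$$\sum_i\Big(3\xi_{i,n_i}+C-\tfrac14(|n_{i+1}-n_i|-1)_+^2\Big).$$

Take exponential moments, use independence in $i$, and sum over $(n_i)$. ∎

We record three consequences. First, (3.2) and superadditivity give $\sigma_{j+1}\le C\sigma_j$.

Second, apply the same bounds at scale $j-n$ with $n$ large. In the units of scale $j$, both $|X_t|$ and the supremum in (3.2) then have exponential moments of every order, uniformly in large $j$.

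Third, the passage times are asymptotically equicontinuous on compact subsets of $\{s<t\}$. Indeed, to move an endpoint, reroute the geodesic over a short time and use (3.1). Every sequence of scales tending to infinity therefore has a subsequence along which $L$ converges to a continuous field. The limit inherits independent increments, the symmetries, and the composition law, since geodesics are confined by (3.2).

### 3.2. Record scales

**Lemma 3.2.** *There is $c_0>0$ such that, for all large records $j$,*

$$\mathbf P\{X_{\ell_j}\ge c_0\sigma_j\}\ge c_0,\qquad\mathbf P\{X_{\ell_j}\le-c_0\sigma_j\}\ge c_0.$$

*Proof.* Fix $t,\epsilon,\lambda>0$. Let $\bar L_i$ be the best passage time from $[0,\epsilon]\times\{0\}$ to $[i\epsilon,(i+1)\epsilon]\times\{t\}$. Then $\mathbf Ee^{\lambda X_{kt}}\le(\sum_i\mathbf Ee^{\lambda\bar L_i})^k$. Since $\mathbf EX_{kt}/k\to0$, Jensen's inequality gives

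$$\sum_i\mathbf Ee^{\lambda\bar L_i}\ge1.\tag{3.3}$$

Pass to a subsequential limit along records, keeping the notation. The exponential moments preserve (3.3).

We claim that either $X_t=0$ a.s. or $\mathbf P\{X_t>0\}>0$. Suppose instead that $X_t\le0$ a.s. and $\mathbf P\{X_t=0\}<1$. By shear invariance and continuity, $\hat L\le0$ for all endpoints at time lag $t$, and hence at lag $kt$. The event $X_{kt}=0$ forces each intermediate position to be $0$. Its probability is therefore at most $\mathbf P\{X_t=0\}^k$, which is less than $1/4$ for large $k$. Apply (3.3) at lag $kt$, with $\epsilon$ so small that $\mathbf P\{\bar L_i=0\}<1/3$ for $|i|\le1$. As $\lambda\to\infty$, the sum tends to a number below $1$. This proves the claim.

Because the scales are records, the limit has $X_t\not\equiv0$ for some $t\in(0,1]$. Thus $\mathbf P\{X_1>0\}\ge\mathbf P\{X_t>0\}\mathbf P\{X_{1-t}\ge0\}>0$. Since $\mathbf EX_1\le0$, also $\mathbf P\{X_1<0\}>0$. Compactness gives a uniform $c_0$. ∎

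**Lemma 3.3.**

(a) *For $i\le j$, we have $\sigma_j\le C(1+j-i)3^{(j-i)/2}\sigma_i$.*

(b) *There is $\delta_0>0$ such that $[1,k]$ contains at least $4\delta_0k$ good scales for all large $k$.*

(c) *For $n\ge1$, every good $j\ge Cn$ has a record in $[j-Cn,j-n]$.*

*Proof.* (a) It suffices to treat large records $j$. Divide $[0,\ell_j]$ into $k=3^{j-i}$ slabs. In the units of scale $i$, resampling a slab lowers the passage time by at most $\xi+\xi'+C\log(2+2\|\gamma\|)$, where $\gamma$ is the geodesic. By (3.2), $\|\gamma\|/k$ has uniform exponential tails. Lemma 3.2 and the Efron–Stein inequality give

$$c\sigma_j^2\le\operatorname{Var}X_{\ell_j}\le Ck(1+\log k)^2\sigma_i^2.$$

(b) By (2.2) and (3.2), with probability at least $1/2$, the geodesic for $X_{\ell_j}$ has at most $C\ell_j$ vertices and stays within $Cw_j$ of $0$. Segments of duration at least $c$ then cover half its time interval. Adding a point with mark bounded below, close enough to the middle half of such a segment, gains at least $c$.

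So the mean gain from an added point has integral at least $c\ell_j$ over a box of area $C\ell_jw_j$. The variance dominates the squared $L^2$ norm of this mean gain, which is the first chaos [LP, Chapter 18]. Hence $\sigma_j^2\ge c\ell_j/w_j$, that is, $\sigma_j\ge c\ell_j^{1/5}$.

The sequence $\log_3\sigma_j-j/10$ thus grows at least linearly and has bounded increments. Its running maxima, which are the good scales, have positive lower density.

(c) If $(j-n',j-n]$ contains no record, then $\sigma_{j-n}\le3^{n'/20}\sigma_{j-n'}\le3^{-n'/20}\sigma_j$. Also $\sigma_{j-n}\ge C^{-n}\sigma_j$. Hence $n'\le Cn$. ∎

### 3.3. Localization of geodesics

Let $R_i(p)$ be the supremum of $|\hat L|/\sigma_i$ over endpoints in $p+[-w_i,w_i]\times[-\ell_i,\ell_i]$. For $M\ge1$, call scale $j$ *$M$-calm at $p$* if

$$R_i(p)\le M(1+|i-j|)\quad\text{for all }i\ge0.$$

For fixed $p$ this has probability at least $1-Ce^{-cM}$.

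**Lemma 3.4.** *Suppose $j$ is $M$-calm at the origin. Use the units of scale $j$, and let $\gamma$ be a geodesic to the line at time $N$.*

(a) *If $\gamma$ starts at $(y,s)$ with $|s|\le2$, then $|\gamma(t)|\le CM(1+|y|+|t|^{4/5})$.*

(b) *If $\gamma$ passes through the origin, then $|\gamma(t)|\le CM(1+|t|^{4/5})$ for all $t\ge-N$ in its domain.*

(c) *For $|s|\le2$, we have $|H(y,s)-H(0,s)|\le C_M(1+|y|)$.*

*Proof.* Take the smallest box of scale $i\ge j$ that contains both endpoints, and apply Lemma 3.3(a). This gives

$$|\hat L(x,s;y,t)|\le CM\big(1+|x|^{3/4}+|y|^{3/4}+|s|^{3/5}+|t|^{3/5}\big).\tag{3.4}$$

The form of this bound survives recentering at $(y,s)$ and dividing time, space, and weight by $T_0$, $T_0^{4/5}$, and $T_0^{3/5}$, where $T_0=(1+|y|)^{5/4}$. So for (a) we may assume that $\gamma$ starts at the origin.

Let $\Lambda=\max_t|\gamma(t)|/(1\vee t)^{4/5}$ be attained at $t$, and put $T=1\vee t$. If $2T\le N$, then $\gamma(t)$ deviates from the chord over $[0,2T]$ by at least $(1-2^{-1/5})\Lambda T^{4/5}$. Thus (2.4) gives $\Lambda^2\le CM(1+\Lambda^{3/4})$. If $2T>N$, comparison with the geodesic to $(0,N)$ gives the same inequality. This proves (a).

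For (b), apply (2.4) at the times $-t,0,t$. The excess is $(\gamma(-t)+\gamma(t))^2/(2t)$.

For (c), join each starting point to the other's geodesic at time $s+T_0$. By (a), this costs at most $C_MT_0^{3/5}$. If $s+T_0>N$, both values of $H$ already satisfy this bound. ∎

### 3.4. Disjoint geodesics separate

**Lemma 3.5.** *Given $M,\delta,\eta>0$, there are $n_0$ and $\epsilon>0$ with the following property, in the units of every large good scale. For any time interval $I$ of length $\delta$, the probability is at most $\eta$ that two geodesics over $I$ stay in $[-M,M]$, share no Poisson point, and are within $\epsilon$ of each other at all times in $I\cap3^{-n_0}\mathbb Z$.*

*Proof.* Shrink $I$ to a triadic interval. Choose $a$ so that, with probability at least $1-\eta/3$, all geodesics over $I$ in $[-M,M]$ have weight at least $-a$. Let $G_*$ be the best weight of a path that is in $[-M,M]$ at all grid times.

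We first show that $\mathbf P\{G_*\le-a-3\}\ge c_1>0$, uniformly in large $n_0$. Lemma 3.3(a) and (c) give a record at bounded distance below the current scale whose duration $\tau$ and weight unit $s$ make $s/\tau$ as large as we wish. In a slab of duration $\tau$, cover the pairs of endpoints in $[-M,M]$ by boundedly many small boxes. By Lemma 3.2 and equicontinuity, each box satisfies $\sup\hat L\le-c_0s/2$ with probability at least $c_0/2$. These events are decreasing. The Harris inequality, over all boxes and slabs, proves the assertion.

Now split $I$ into slabs of duration $3^{-n_0}$. On each slab define two kernels. The *single* kernel at $(x,y)$ is the best weight of a crossing path with endpoints within $\epsilon$ of $x$ and $y$. The *double* kernel is the best minimum weight of two such paths that share no Poisson point. Independently for each slab, use the double kernel with probability $p$. Let $G$ be the best sum of kernels with all positions in $[-M,M]$.

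Given $n_0$, choose $\epsilon$ small. By equicontinuity, outside an event of probability $\min(c_1/2,\eta/3)$, we have $G\le G_*+1$ when $p=0$, and the event in the lemma together with the bound $-a$ forces $G\ge-a-1$ when $p=1$.

Put $Y=\min(1,(G+a+2)_+)$. Let $Y_i$ and $Y_i^{(2)}$ be its values with slab $i$ made single and double. Let $Y_i'$ be $Y_i$ with slab $i$ resampled. Given the other slabs, the BK inequality shows that $Y_i^{(2)}$ is stochastically smaller than $\min(Y_i,Y_i')$. Therefore

$$u_i:=\mathbf E_p[Y_i-Y_i^{(2)}]\ge\tfrac12\mathbf E_p|Y_i-Y_i'|,\qquad-\frac d{dp}\mathbf E_pY=\sum_iu_i.$$

By (3.1), $|Y_i-Y_i'|\le\beta:=3^{-n_0/80}$ outside an event of probability $Ce^{-c/\beta}$. The Efron–Stein inequality gives

$$\operatorname{Var}_pY\le\sum_i\mathbf E_p(Y-Y_i')^2\le(2p+4\beta)\sum_iu_i+C3^{n_0}e^{-c/\beta}.$$

The integral of $\sum_iu_i$ over $p\in[0,1]$ is at most $1$, while $\int_0^1dp/(2p+4\beta)\to\infty$. Hence $\min_p\operatorname{Var}_pY\to0$ as $n_0\to\infty$. By monotonicity in $p$,

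$$\operatorname{Var}_pY\ge\mathbf P_0\{Y=0\}\mathbf P_1\{Y=1\}\ge\tfrac12c_1\mathbf P_1\{Y=1\}.$$

So $\mathbf P_1\{Y=1\}\le\eta/3$ for large $n_0$. ∎

**Corollary 3.6.** *For fixed $x<x'$, the time $t_m$ is tight as $N\to\infty$. The limits $B^\lambda$ in Theorem 2.2 exist.*

*Proof.* Translation invariance gives $\mathbf E[\gamma'(t)-\gamma(t)]=x'-x$. Apply Markov's inequality and Lemmas 3.4 and 3.5 at a large good scale. This gives tightness.

For existence, a shear reduces the problem to $B^0$. Fix $\lambda,x_0>0$ and starting points in $[-x_0,x_0]$. By Lemmas 3.3(a) and 3.4(a), the geodesics for $H^0_{N'}$ are at distance $o(N)$ from $0$ at time $N$, in probability and uniformly in $N'\ge N$. Those for $H_N^{\pm\lambda}$ are at $\pm\lambda N+o(N)$. With high probability, the quadrangle inequality therefore traps the increments of $H^0_{N'}$ between those of $H_N^{-\lambda}$ and $H_N^\lambda$. The difference $H_N^\lambda-H_N^{-\lambda}$ is nondecreasing, with mean increment $8\lambda x_0$ over $[-x_0,x_0]$. Letting $\lambda\to0$ proves the Cauchy property. ∎

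## 4. Resampling near the coalescence point

### 4.1. Statement and setup

Fix $\delta\in(0,1/3]$, a large $M$, and parameters $\epsilon,n_0$. Say that scale $j$ *collapses at* $(x_0,t_0)$ if there are two geodesics over $[t_0-\delta\ell_j,t_0-\delta\ell_j/2]$ that stay within $M^2w_j$ of $x_0$, share no Poisson point, and are within $\epsilon w_j$ of each other at all times in $\ell_{j-n_0}\mathbb Z$.

A *cell* is a set $\mathcal C=J\times[a,a+\ell_j)$ with times in $(0,N)$, where $J$ is an interval, possibly $\mathbb R$. Given $W$, let $\mathcal S$ be the event that:

- $2\ell_j\le t_m\le N/2$;
- $j$ is $M$-calm at $m$ and does not collapse at $m$;
- $m\in\mathcal C$, at distance at least $\delta\ell_j$ from the top and bottom and $4Ww_j$ from the sides.

**Proposition 4.1.** *For each $\eta>0$ there are $W$ and $C_*$, and for each large good $j$ a probability measure $\nu_j$, with the following property. For all $x,x',N$ and every cell $\mathcal C$, there is a variable $Z\in[0,1]$ that vanishes unless $m\in\mathcal C$. It is a function of $\Pi$ and an independent variable $\theta$. For each event $F\in\sigma(\Pi|_{\mathcal C^c},D)$ there is a number $\mu(F)$ such that:*

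(a) *$\mathbf E[Z\Psi(K);F]\ge\mu(F)\nu_j(\Psi)$ for all Borel $\Psi\ge0$, and $\mathbf E[Z;F]\le(1+\eta)\mu(F)$.*

(b) *$\mathbf P(F\cap\mathcal S)\le C_*\mu(F)$.*

(c) *Let $\mathcal C'\subset\mathcal C$ have width at most $w_{j-\lceil k/2\rceil}$, and let its time interval be one of the $3^k$ equal parts of that of $\mathcal C$. Consider two configurations that agree off $\mathcal C'$ and have the same $D$ and $\theta$. Suppose that in both, $m\in\mathcal C'$ and $j$ is $k$-calm at $m$. Then their values of $Z$ differ by $o(1)$ as $k\to\infty$, uniformly in $j,x,x',N,\mathcal C$.*

The proof occupies the rest of this section. We use the units of scale $j$, shift the time interval of the cell to $[0,1]$, and condition on $\Pi|_{\mathcal C^c}$.

First fix two constants depending only on $\nu$. By Lemma 3.5 and Markov's inequality, choose $r\in(0,1/4)$ so that, for $0\le s\le1/9$, the two geodesics from $(\pm2r,s)$ to $(\pm2r,1/2)$ meet before time $1/3$ with probability at least $0.9$. By (3.1), choose a power $t_*\le1/9$ of $1/3$ so that, for $0\le s\le t_*$, the geodesics from $(\mp r/2,s)$ to $(\pm2r,1/2)$ both avoid $0$ until time $t_*$ with probability at least $0.9$.

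Let $f(y),f'(y)$ be the passage times from the two starting points to $(y,0)$, and let $h(y)=H(y,1)$. These functions are now fixed. The difference $f'-f$ is continuous and nondecreasing. If it takes the value $c$ exactly once, call that point $z(c)$. Let $z_0(c)$ be the nearest point of $\frac r2\mathbb Z$, and put $V_c=\max(f+c,f')$.

We treat each value of $z_0$ separately, take it as the spatial origin, and sum at the end. The *value* of a path crossing the slab is

$$\mathcal V_c(\zeta)=V_c(\zeta(0))-V_c(0)+A(\zeta)+h(\zeta(1))-h(0).$$

When $c=D$, both $\gamma$ and $\gamma'$ maximize it. They start weakly to the left and to the right of $z(c)$, respectively.

Let $M_1$ be a large constant depending on $M$. Call $c$ *admissible* if $z(c)$ is defined, the cell contains $[-3W,3W]\times[0,1)$, and both $V_c-V_c(0)$ and $h-h(0)$ are at most $M_1(1+|y|)$ everywhere and at least $-M_1$ on $[-1,1]$.

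Let $O_c$ be the event that every path $\zeta$ in $\{|y|\ge3W/2\}\times[0,1]$ satisfies

$$A(\zeta)\le M_1\|\zeta\|-(\operatorname{ran}\zeta)^2,$$

and that every such path crossing the slab has $\mathcal V_c(\zeta)\le M_1$. This event is decreasing. Let $\pi(c)$ be its conditional probability. We need no lower bound on $\pi(c)$, because the same factor occurs in both of our estimates.

**Lemma 4.2.** *For suitable $M_1$ and all $W\ge M_1$, the following hold a.s. on $\mathcal S$: $D$ is admissible, $O_D$ occurs, and $\gamma,\gamma'$ stay in $[-M_1,M_1]$ during the slab.*

*Proof.* The number $D$ lies between the values of $f'-f$ at $\gamma(0)$ and $\gamma'(0)$. For fixed distinct predecessors of $m$, the difference of the two incoming energies is a nonconstant analytic function of $m$. By the Mecke formula, $D$ therefore a.s. avoids the countably many values that $f'-f$ takes more than once.

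Lemma 3.4 confines the geodesics, and hence $z(D)$. It also gives both bounds on $h$. By optimality,

$$V_D(y)-V_D(\gamma(0))\le H(\gamma(0),0)-H(y,0)\le C_M(1+|y|).$$

Leaving $\gamma$ at time $-1$ gives $V_D(y)\ge V_D(\gamma(0))-C_M$ for $|y|\le1$. Thus $D$ is admissible and $\mathcal V_D(\gamma)\le C_M$. Together with (2.5) and (3.4), this gives $O_D$. ∎

### 4.2. Upper bound on the density of a tie

Let $P=[-W,W]\times[0,1]$, and let $\Xi$ be an auxiliary copy of $\Pi$. Let $\varphi$ be piecewise linear with $0\le\varphi\le1$ and $\varphi(0)=\varphi(1)=0$. For each $|\theta|\le W/10$, we may realize the environment so that it contains the image of $\Xi\cap\{|y|\le2W\}$ under the shear by $\theta\varphi$, and is independent Poisson in the rest of the cell.

Let $D_P(\theta)$ be the analogue of $D$ with both geodesics confined to the image of $P$ during the slab. By (2.3), it is the difference of two convex functions of $\theta$ with bounded derivatives. It is determined by $\Xi\cap P$, which is independent of every $O_c$.

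Put $d(t)=\gamma'(t)-\gamma(t)$. On $\mathcal S$, we have $d>\epsilon$ at some grid time in $[t_m-\delta,t_m-\delta/2]$. Choose $n_1\ge n_0$ large, with $3^{-n_1}<\delta/4$. Lemma 3.4 at scale $j-n_1$ then gives $d\le\epsilon/2$ on $[t_m-2\cdot3^{-n_1},t_m]$. So $d$ changes by at least $\epsilon3^{-n_1}/2$ across some grid interval of length $3^{-n_1}$ that ends by time $t_m-3^{-n_1}$.

There are boundedly many choices of this interval. Fix one. Let $\varphi$ rise from $0$ to $1$ across it, equal $1$ until time $1-\delta/2$, and then return to $0$. On the corresponding event, $D=D_P(\theta)$. Moreover, $|D_P'(\theta)|\ge\epsilon$ whenever both convex functions are differentiable at $\theta$.

For $\theta\in[0,1]$, the derivative $D_P'$ has total variation at most $C$. Between two solutions of $D_P=c$ with $|D_P'|\ge\epsilon$, it varies by at least $\epsilon$. There are therefore at most $1+C/\epsilon$ such solutions. Average over $\theta\in[0,1]$ and change variables. For every Borel set $E$ of admissible values, we obtain

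$$\mathbf P\{\mathcal S,\ D\in E\}\le C\int_E\pi(c)\,dc.\tag{4.1}$$

The same argument gives an extra factor $\mathbf P(\mathcal E)$ if the event being bounded also forces, for every $\theta$, a fixed event $\mathcal E$ of $\Xi\cap P$.

### 4.3. Construction of the gates

We may assume that $\eta$ is small. Let $n$ be a large integer, chosen last, and put

$$Q=n^{12},\qquad T=n^9,\qquad W=n^8,\qquad\rho=\eta r/10.$$

Thus $W\ll T\ll Q\ll W^2$. Choose a record $i\in[j-Cn,j-n]$. Put $k_*=\lceil Q\sigma_j/(c_0\sigma_i)\rceil+1$ and $\tau=k_*\ell_i/\ell_j$. Then $n^2\le k_*\le3^{Cn}$ and $\tau\le CQ3^{-n/3}$. The *thin slabs* are $[0,\tau]$ and $[1/2,1/2+\tau]$. The two remaining parts of $[0,1]$ are the *thick slabs*. All events in this subsection concern $\Xi$.

Let $p(a)$ be the probability that some path crosses $[-\rho,\rho]\times[0,\tau]$, stays inside it, and has weight greater than $a$. Concatenating $k_*$ events from Lemma 3.2 gives $p(Q)\ge e^{-Ck_*}$. Also $p(Q/2)\le Ce^{-cQ}$. The interval $[Q/2,Q]$ holds about $n^3/2$ steps of size $T$, so $-\log p$ cannot grow by a factor $6/5$ at each step. We can therefore fix $a\in[Q/2,Q]$ with

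$$p(a-T)\le p(a)^{5/6}.\tag{4.2}$$

Call a crossing of a thin slab *high* if it stays in $[-2W,2W]$ and has weight greater than $a-T$. Let $\mathcal U$ be the following decreasing event.

1. Every path in $[-2W,2W]$ whose time interval lies in a thin slab satisfies $A(\zeta)\le C_2Q-(\operatorname{ran}\zeta)^2/(4\tau)$.
2. Among high paths of range at most $\rho$, there are no three in the first thin slab, and no two in the second, that pairwise share no Poisson point.

Apply (3.2) at scale $i$, with a union bound over starting intervals. For large $C_2$, condition 1 fails with probability at most $p(a)^3$ in each slab. It forces every high path to have range at most $\rho$. By the BK inequality and (4.2), condition 2 fails in the two slabs with probabilities at most $(CW/\rho)^3p(a)^{5/2}$ and $(CW/\rho)^2p(a)^{5/3}$.

Say that a thin slab has a *gate* at $y$ if a crossing of weight greater than $a$ stays within $\rho$ of $y$, and the best crossing within $2\rho$ of $y$ has weight in $[a',a'+1]$. We can choose $a'\in[a,C_2Q]$ so that a gate has probability at least $p(a)/(2C_2Q)$.

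Let $\mathcal A$ be the event of gates at $\pm r$ in the first thin slab and at $0$ in the second. The three gates are independent, and so are the two slabs. The preceding bounds give $\mathbf P(\mathcal U\mid\mathcal A)\ge1-\eta$ for large $n$. On $\mathcal A\cap\mathcal U$, condition 2 implies that

$$\begin{gathered}\text{every high path stays within }2\rho\text{ of a gate, and}\\ \text{any two high paths at the same gate share a Poisson point.}\end{gathered}\tag{4.3}$$

Let $\mathcal R\ge1$ be the least number for which the following hold in each thick slab. Passage times confined to $[-2W,2W]$ satisfy $\hat L(x,s;y,t)\le\mathcal R(1+|x|+|y|)$. Those confined to $P$ satisfy $\hat L\ge-\mathcal R$ when $|x|,|y|\le1$. By Lemma 3.1 there is $R_0$, independent of large $n$, with $\mathbf P\{\mathcal R>R_0\}\le\eta$. Put

$$\Gamma=\mathbf 1_{\mathcal A\cap\mathcal U}\min\big(1,(R_0+1-\mathcal R)_+\big),\qquad\bar\Gamma=\mathbf E[\Gamma\mid\Xi\cap P].$$

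Then $\mathbf E\Gamma\ge(1-2\eta)\mathbf P(\mathcal A)$. Given $\Xi\cap P$, the variable $\Gamma$ decreases in the remaining points.

### 4.4. Lower bound through the gates

Take $\varphi(t)=\min(t,3(1-t))$ and $|\theta|\le\Theta$. The constant $\Theta$ will depend on $M_1$ and $R_0$, but not on $n$. By (2.3), the shear adds

$$2\theta\zeta(0)-8\theta\zeta(3/4)+6\theta\zeta(1)-3\theta^2\tag{4.4}$$

to the weight of a crossing path $\zeta$. Below, $C'$ denotes constants independent of $n$.

**Lemma 4.3.** *Suppose that $\Gamma>0$, $c$ is admissible, and $O_c$ holds. On each side of $z(c)$ there starts a path of value at least $2a'-C'$. For large $n$, every path of value at least $2a'-C'-1$ is the image of a path that stays in $[-W/3,W/3]$ and is high in both thin slabs. For paths confined to the image of $P$, the same holds whenever $\bar\Gamma>0$, without assuming $O_c$.*

*Proof.* For the first claim, take the best crossing at the gate $\pm r$, join it to the best crossing at the third gate, and continue through $(0,3/4)$ to $(0,1)$.

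A path that stays in $\{|y|\ge1.5W\}$ has value at most $M_1$. Suppose a path visits both $\{|y|\le1.5W\}$ and $\{|y|\ge1.9W\}$. Cut it at its alternating hitting times of these sets. Each piece lies in $\{|y|\le1.9W\}$ or in $\{|y|\ge1.5W\}$. By $\Gamma>0$ or by $O_c$, its weight, together with any endpoint term, is at most $C'Q-(\operatorname{ran})^2/5$. At least one piece has range at least $0.4W$, and so do all but the first and last. Since $Q\ll W^2$, the total value is negative.

Every remaining path is the image of a path $\zeta$ in $[-2W,2W]$. Its value is at most the sum of its two thin weights, plus $C'(1+\|\zeta\|)$, minus its squared ranges in the thick slabs. By (4.3), each thin weight is at most $a'+1$. If one crossing is not high, the value is at most $2a'-T+C'W$, which is too small. If both are high, each thick piece starts in $[-1,1]$. The squared ranges then force $\|\zeta\|\le C'\le W/3$.

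The last assertion follows by deleting the points outside $P$, which can only increase $\Gamma$. ∎

Suppose $\bar\Gamma>0$. Let $G_-$ and $G_+$ be the best values of paths confined to the image of $P$ that start to the left and to the right of $z(c)$. Their maximizers use the gates $-r$ and $r$, respectively, and both use the third gate.

Compare this with the *reference problem*, in which $V=h=0$, $z=0$, and $\theta=0$. By (4.3), corresponding maximizers of the two problems share a Poisson point in each thin slab. The terms (4.4) play no role between these points. By uniqueness, the maximizers agree on $[\tau,1/2]$.

Deleting a point at a time in $(\tau,1/2)$ also lowers $G_\pm$ by the same amount in both problems. To see this, take a maximizer of one problem after the deletion and a maximizer of the other before it. Lemma 4.3 applies to both, so they meet in each thin slab. Exchanging their middle parts gives one inequality between the two losses. Symmetry gives the other.

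Let $\mathcal Y$ be the event that $\bar\Gamma>0$ and that the two reference maximizers first meet at a time in $[t_*,1/3)$. On $\mathcal Y$, define $K_0$ from them as in (2.6), in the original units. The choice of $r$ and $t_*$, the ordering of geodesics, and independence between slabs give

$$\mathbf P(\mathcal Y)\ge\tfrac12\mathbf P(\mathcal A),\qquad\mathbf P(\mathcal Y)-\mathbf E[\bar\Gamma;\mathcal Y]\le2\eta\mathbf P(\mathcal A).\tag{4.5}$$

At $\theta=0$, the proof of Lemma 4.3 bounds $|G_+-G_-|$ in terms of $M_1$ and $R_0$ alone. The two maximizers may be taken to agree after they meet. By (4.4), the derivative of $G_+-G_-$ in $\theta$ therefore lies in $4r[1-\eta,1+\eta]$. Fix $\Theta$ so large that $G_+-G_-$ has exactly one zero in $[-\Theta,\Theta]$.

Since $f'-f$ takes the value $c$ only once, $G_+=G_-$ is equivalent to $D_P(\theta)=c$. Almost everywhere on the set where $D_P$ is admissible, $D_P'$ obeys the same derivative bounds. Hence

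$$\frac1{4r(1+\eta)}\int_E\pi\ \le\ \int_{-\Theta}^\Theta(\mathbf 1_E\pi)(D_P(\theta))\,d\theta\ \le\ \frac1{4r(1-\eta)}\int_E\pi.\tag{4.6}$$

*Proof of Proposition 4.1.* Let $\theta$ be uniform on $[-\Theta,\Theta]$. Put $Z=0$ unless $D$ is admissible. Otherwise undo the shear around $z_0(D)$ and put

$$Z=\Gamma\,\mathbf 1_{O_D}\,\mathbf 1\{t_m\in[t_*,1/3)\}.$$

Suppose $\Gamma>0$, and let $c$ be admissible with $O_c$ holding. By Lemma 4.3, the confined and unconfined maximizers of $\mathcal V_c$ coincide. So $D=c$ if and only if $D_P(\theta)=c$. In that case $\min(e,e')$ is the decrease of $\max\mathcal V_c=G_+=G_-$ when $m$ is deleted. Thus $K=K_0$ whenever $Z>0$. It follows that

$$\mathbf E[Z\Psi(K);D\in E]=\frac1{2\Theta}\int_{-\Theta}^\Theta\mathbf E\Big[\Psi(K_0)\mathbf 1_{\mathcal Y}\,\big(\mathbf 1_E(c)\,\mathbf E[\Gamma\mathbf 1_{O_c}\mid\Xi\cap P]\big)\big|_{c=D_P(\theta)}\Big]\,d\theta.$$

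By the Harris inequality, the inner conditional expectation lies between $\bar\Gamma\pi(c)$ and $\pi(c)$.

Given the exterior and $z_0$, an event $F$ specifies a set $E$ of admissible values. Define

$$\nu_j(\Psi)=\frac{\mathbf E[\Psi(K_0)\bar\Gamma;\mathcal Y]}{\mathbf E[\bar\Gamma;\mathcal Y]},\qquad\mu(F)=\frac{\mathbf E[\bar\Gamma;\mathcal Y]}{8r\Theta(1+\eta)}\ \mathbf E\sum_{z_0}\int_E\pi,$$

where the last expectation is over the exterior. Then (4.5) and (4.6) give (a), after replacing $\eta$ by $\eta/C$. The probability $\mathbf P(\mathcal A)$ is bounded below uniformly in large good $j$, so (4.1) gives (b).

For (c), we may assume that one value of $Z$ is positive. For large $k$, the box $\mathcal C'$ then lies in $[-W/2,W/2]\times[t_*,1/3]$. Only $\mathcal R$ can differ between the two configurations. In both, calmness gives $|\hat L|\le Ck^23^{-k/40}$ between points of $\mathcal C'$. By (3.4), the geodesics between such points have range at most $1$. Replace the part of a path between its first and last visits to $\mathcal C'$ by such a geodesic in the other configuration. This shows that the passage times defining $\mathcal R$ differ by at most $Ck^23^{-k/40}$. ∎

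Return to the original units. Call a property of a point $p$ *local* if it is invariant under spatial translations and is determined by the Poisson points in, and the geodesics between points of, the square $p+[-\sqrt{\ell_j},\sqrt{\ell_j}]^2$.

**Corollary 4.4.** *Suppose that, for each unit square, a local property holds at some point of that square with probability at most $\beta$. Then, for large good $j$,*

$$\mathbf P\{\mathcal S,\ m\text{ has the property}\}\le C\big(\ell_j^2\beta+e^{-c\sqrt{\ell_j}}\big)\,\mathbf P\{m\in\mathcal C\}.$$

*Proof.* In Section 4.2, the function $\varphi$ equals $1$ at all times of the square around $m$, so the shear acts there as a translation. On $\mathcal S$, the relevant geodesics stay in the image of $P$, by (3.4). Thus the event forces the following event $\mathcal E$: in the configuration $\Xi\cap P$, some point within $(M_1+1)w_j$ of the center line, whose square lies in the slab, has the property.

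By (3.1), confinement to $P$ changes the relevant geodesics of $\Xi$ with probability at most $Ce^{-c\sqrt{\ell_j}}$. So $\mathbf P(\mathcal E)\le C(\ell_j^2\beta+e^{-c\sqrt{\ell_j}})$. Use the remark after (4.1), together with $\mu(\Omega)\le\mathbf EZ\le\mathbf P\{m\in\mathcal C\}$. ∎

## 5. The law at the coalescence point

### 5.1. Tightness

Let $C_1=\lceil2/\delta_0\rceil$ and $b=16C_1$, and take $0<\delta\le\delta_0$. Call a point $p$ *$k$-bad* if one of the following holds.

1. $\sum_{i\le k}R_i(p)>A_0k$.
2. More than $\delta k$ good scales $i\le k$ collapse at $p$.
3. The square $p+[-\ell_k,\ell_k]^2$ contains more than $\ell_k^3/2$ Poisson points, or it contains two Poisson points joined by a segment of speed at least $\ell_k^b$ and energy at most $\ell_k^3$.

We choose the parameters so that

$$\mathbf P\{\text{some point of a given unit square is }k\text{-bad}\}\le C\ell_k^{-2b}.\tag{5.1}$$

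For condition 1, cut time at distances $\ell_0,\ell_1,\dots$ on each side of the square. Apply (3.1) to the resulting slabs, and let the excess in (2.4) absorb the logarithms. Uniformly over the square, this gives

$$R_i(p)\le C+C\sum_{u\le i+1}3^{-(i-u)/20}\xi_u,$$

where the $\xi_u$ are independent with bounded $\psi$-norms. A large $A_0$, independent of $\delta$, gives the required bound.

Next take $M\ge4A_0/\delta$ large. The collapse events of different scales use disjoint time intervals. To cover a unit square of centers, shrink these intervals and widen the spatial windows slightly. Lemma 3.5 lets us choose $\epsilon$ and $n_0$ so that each large good scale collapses with probability as small as we wish. A binomial bound then handles condition 2.

For condition 3, the set $\{(x,t):t>0,\ x^2/t\le E,\ |x|/t\ge u\}$ has area $O(E^2u^{-3})$. The Mecke formula bounds the expected number of pairs by $C\ell_k^{8-3b}$. The Poisson tail bound handles the point count. This proves (5.1).

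Let $k^*$ be the largest $k$ for which $m$ is $k$-bad, or $0$ if there is none. It is finite by Borel–Cantelli. We claim that

$$\begin{gathered}\text{if }k^*<k\text{, then all but }2\delta k\text{ good scales }j\le k\\ \text{are }M\text{-calm at }m\text{ and do not collapse there.}\end{gathered}\tag{5.2}$$

Indeed, an index $i\le2k$ spoils the calmness of at most $2R_i/M$ scales, for a total of at most $4A_0k/M$. An index $i>2k$ spoils none, because $R_i\le A_0i\le M(i-k)$. This count is valid for every calmness parameter $M\ge2A_0$.

**Proposition 5.1.** *Uniformly in $x<x'$ and $N\ge2$,*

$$\mathbf P\{k^*\ge k,\ t_m\le N/2\}\le C_\delta\,\ell_k^{-7b/4},\qquad\mathbf E[K^{3/2};\,t_m\le N/2]\le C.$$

*Proof.* Suppose $k^*=k$ is large. Apply (5.2) with $C_1k$ in place of $k$. By Lemma 3.3(b), some good $j\in[2k,C_1k]$ is calm and does not collapse at $m$.

If $t_m\le2\ell_{C_1k}$, Lemma 3.4(b) gives $|x_m-x|\le\ell_{C_1k}^2$. By (5.1), this case has probability at most $C\ell_k^{3C_1-2b}$.

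Otherwise $\mathcal S$ holds for one of the cells $\mathbb R\times[a,a+\ell_j)$ with $a\in\ell_{j-1}\mathbb Z$. Being $k$-bad is a local property at scale $j$. Each point belongs to at most three of these cells, so the probabilities $\mathbf P\{m\in\mathcal C\}$ sum to at most $3$. Corollary 4.4, summed over cells and over $j$, again gives the bound $C\ell_k^{3C_1-2b}$. Summing over $k$ proves the first assertion.

Now suppose $k^*<k$, with $k$ large. Some scale $j\le k$ is calm at $m$. Both geodesics therefore stay within $\ell_k$ of $x_m$ for $|t-t_m|\le1$. Comparison with the chord bounds their energies during this time by $\ell_k^3$.

An incoming segment of speed at least $\ell_k^b$ must then begin at $(x,0)$ or $(x',0)$, since $m$ is not $k$-bad. The area bound above shows that such a segment exists with probability at most $C\ell_k^{-2b}$. Hence $\mathbf P\{K>4\ell_k^b,\ t_m\le N/2\}\le C\ell_k^{-7b/4}$, which gives the moment bound. ∎

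Call a sequence of triples $(x,x',N)$ *separated* if $t_m\to\infty$ and $t_m/N\to0$ in probability. On $\{t_m\le N/2\}$, Lemma 3.4 bounds $x'-x$ in terms of $k^*$ and $t_m$. So by Proposition 5.1 and Corollary 3.6, a sequence is separated if $x'-x\to\infty$ and $N$ grows fast enough.

### 5.2. Decoupling

**Proposition 5.2.** *There is $\chi\in(0,\infty)$ with the following property. Along any separated sequence, let $Y$ be a uniformly bounded function of $H(\cdot,0)$ whose Lipschitz constant in the supremum norm tends to zero. Then*

$$\mathbf E[KY;\,t_m\le N/2]-\chi\,\mathbf EY\to0.$$

*Proof.* Fix a Borel function $\Psi$ with $0\le\Psi\le1$, and a small $\eta>0$. Put $\delta=\eta\delta_0$. Choose the parameters of Section 5.1, and then those of Proposition 4.1.

For $j\le J$, tile the plane by cells of duration $\ell_j$ whose width is the least power of $3$ above $8Ww_j/\delta$. These tilings are nested. Shift them all by one independent vector, uniform in a cell of level $J$. Let $\mathcal G_j$ be generated by the shift, the level-$j$ cell containing $m$, the environment outside that cell, and $D$. These $\sigma$-fields increase as $j$ decreases. So

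$$\kappa_j=\mathbf E[\Psi(K)\mid\mathcal G_j]$$

is a bounded martingale. Sum Proposition 4.1 over the cells of level $j$, and write $Z$ and $\mathcal S_j$ for the resulting variable and event.

Let $F=\{\kappa_j>\nu_j(\Psi)+2\eta\}$ or $F=\{\kappa_j<\nu_j(\Psi)-2\eta\}$. Part (a), applied to $\Psi$ and $1-\Psi$, gives

$$\eta\mu(F)\le\big|\mathbf E[Z(\kappa_j-\Psi(K));F]\big|\le\mathbf E|\kappa_j-\kappa_{j-k}|+\mathbf E\big|Z-\mathbf E[Z\mid\mathcal G_{j-k},\theta]\big|.$$

Bound the last term by comparing two conditionally independent samples, using part (c). Part (b) then gives

$$\begin{aligned}\mathbf E|\kappa_j-\nu_j(\Psi)|\le{}&2\eta+\mathbf P(\mathcal S_j^c)\\&+\frac{2C_*}\eta\Big(\mathbf E|\kappa_j-\kappa_{j-k}|+2\mathbf P\{j\text{ is not }k\text{-calm at }m\}+o_k(1)\Big).\end{aligned}\tag{5.3}$$

Average (5.3) over the large good scales in $[k,J]$. For large $J$ there are at least $3\delta_0J$ of them. By Proposition 5.1, the count proving (5.2), and the random shift, for large $J$ and far enough along the sequence,

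$$\sum_j\mathbf P(\mathcal S_j^c)\le C\delta J,\qquad\sum_j\mathbf P\{j\text{ is not }k\text{-calm at }m\}\le CJ/k.$$

Orthogonality of martingale increments gives $\sum_j\mathbf E|\kappa_j-\kappa_{j-k}|\le\sqrt{kJ}$. Choose $k$ large and then $J$ large. The average of $\mathbf E|\kappa_j-\nu_j(\Psi)|$ is then eventually at most $C\eta$. The choices of $k$ and $J$ do not depend on the sequence.

Changing the cell of level $j\le J$ changes each $H(y,0)$ by at most the number of points in its two fillings. This number is tight by Proposition 5.1. Hence $\mathbf E|Y-\mathbf E[Y\mid\mathcal G_j]|\to0$. Writing $\bar\nu(\Psi)$ for the average of the numbers $\nu_j(\Psi)$, we obtain

$$\limsup\big|\mathbf E[\Psi(K)Y]-\bar\nu(\Psi)\mathbf EY\big|\le C\eta.$$

The number $\bar\nu(\Psi)$ does not depend on the sequence. Take $Y=1$ and let $\eta\to0$. It follows that $\mathbf E\Psi(K)$ has the same limit along all separated sequences. The same estimate then shows that $\Psi(K)$ and $Y$ are asymptotically uncorrelated. Truncation and Proposition 5.1 extend both conclusions to $K\mathbf 1\{t_m\le N/2\}$, with a finite limiting mean $\chi$.

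Finally, along a subsequence some fixed good $j\le J$ has $\mathbf P(\mathcal S_j)\ge1/2$. By (a) and (b), the law of $K$ on $\{t_m<\infty\}$ then dominates $\nu_j/(2C_*)$. Since $K>0$ there, $\nu_j(\{0\})=0$. Thus $\chi\ge(2C_*)^{-1}\int\min(u,1)\,\nu_j(du)>0$. ∎

## 6. Brownian limit of the Busemann function

### 6.1. Integration by parts

**Lemma 6.1.** *Let $S=\sum_{k=1}^d\lambda_kH(x_k,0)$, and let $\phi\in C^1$ be bounded with bounded derivative. Let $\gamma$ be the geodesic from $(x,0)$ to the line, where $x\notin\{x_1,\dots,x_d\}$. Then*

$$\mathbf E\Big[\phi(S)\Big(\partial_xH(x,0)-\frac{4(\gamma(N/2)-x)}N\Big)\Big]=\sum_k\lambda_k\operatorname{sgn}(x_k-x)\,\mathbf E\big[(1-2t_m/N)_+K\,\bar\phi_k\big].$$

*In the $k$th term, $m$ and $K$ belong to the pair $x,x_k$. The variable $\bar\phi_k$ is an average of values of $\phi'$ at points within $\sum_i|\lambda_i|$ of $S$.*

*Proof.* Put $\vartheta(t)=(1-2t/N)_+$. Let $v_-,v_+$ be the velocities of $\gamma$ before and after a vertex. Since $\partial_xH=2\dot\gamma(0+)$, summation by parts shows that the factor multiplying $\phi(S)$ equals

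$$-2\sum_{(y,t)\in\Pi\cap\gamma}\vartheta(t)(v_+-v_-).$$

All sums here are absolutely integrable. Indeed, the number $n$ of vertices has exponential tails, and the energy of $\gamma$ is at most $n$. The area bound of Section 5.1 then gives the maximal speed a tail $O_N(u^{-5/2})$.

Define the regret $\varrho(y,t)=H(x,0)-L(x,0;y,t)-H(y,t)$, and define $\varrho_k$ similarly from $x_k$. Adding a point $(y,t)$ with mark $\omega$ raises $H(x,0)$ by $a=(\omega-\varrho)_+$. It changes $S$ to

$$S_\omega=S+\sum_k\lambda_k(\omega-\varrho_k)_+.$$

Where $a>0$, we have $\partial_ya=2(v_+-v_-)$ for the new geodesic. By the Mecke formula, the left side of the lemma equals

$$-\mathbf E\int\vartheta(t)\,\phi(S_\omega)\,\partial_ya\ dy\,dt\,\nu(d\omega).$$

For almost every $t$, the function $y\mapsto\int_0^a\phi(S_{\varrho+u})\,du$ is Lipschitz and compactly supported. Its derivative is

$$\phi(S_\omega)\,\partial_ya+\sum_k\lambda_k\,\partial_y(\varrho-\varrho_k)\int_{\varrho\vee\varrho_k<u<\omega}\phi'(S_u)\,du.$$

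This derivative integrates to zero, so the left side of the lemma equals the corresponding integral of the sum over $k$.

Apply the Mecke formula in reverse. The $k$th term becomes a sum over the common Poisson points of the two geodesics. At such a point, $\partial_y(\varrho-\varrho_k)$ is twice the difference of the incoming velocities. It vanishes except at $m$, where its sign is $\operatorname{sgn}(x_k-x)$. The interval of integration in $u$ has length $\min(e,e')$. ∎

**Proposition 6.2.** *As $R\to\infty$, the finite-dimensional distributions of $R^{-1/2}B^0(R\,\cdot)$ converge to those of a Brownian motion of variance $2\chi$.*

*Proof.* Take $\sum_k\lambda_k=0$ and put

$$S=R^{-1/2}\sum_k\lambda_kH(Rx_k,0),\qquad f(u)=\tfrac12\sum_k\lambda_k\operatorname{sgn}(x_k-u).$$

Then $S=R^{-1/2}\int f(x/R)\,\partial_xH(x,0)\,dx$. Let $N$ grow fast with $R$. By (3.2), the term containing $\gamma(N/2)$ is then negligible.

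Integrate Lemma 6.1 against $R^{-1/2}f(x/R)$. Taking truncations of the identity for $\phi$, Proposition 5.1 gives $\sup_R\mathbf ES^2<\infty$. If $\phi$ is bounded with two bounded derivatives, Proposition 5.2 and dominated convergence give

$$\mathbf E[S\phi(S)]=2\chi\Big(\int f^2\Big)\mathbf E\phi'(S)+o(1).$$

Every limit of $S$ is therefore centered Gaussian with variance $2\chi\int f^2$. Corollary 3.6 lets us replace $H$ by $B^0$. ∎

### 6.2. The fluctuation exponent

Write $\mathcal M_{s,t}(x,y)=\mathcal M(x,s;y,t)$, and let $\diamond$ denote max-plus composition. For example, $(h\diamond\mathcal M_{s,t})(y)=\max_x[h(x)+\mathcal M_{s,t}(x,y)]$.

**Proposition 6.3.** *We have $c\ell_j^{1/3}\le\sigma_j\le C\ell_j^{1/3}$. The fields $L_n$, and the rescaled Busemann functions of Theorem 2.2, are tight. Every subsequential limit $\mathcal M$ of $L_n$ has the following properties.*

(P1) *It is continuous, has independent increments, and satisfies the composition law and the quadrangle inequality. It has the translation, shear, and reflection symmetries of $L$.*

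(P2) *$|\hat{\mathcal M}(x,0;y,t)|\le t^{1/3}\big(\xi_t+C\log(2+t^{-2/3}(|x|+|y|))\big)$, with $\|\xi_t\|_\psi\le C$.*

(P3) *The restrictions of $\mathcal M_{0,t}$ to $(-\infty,0]^2$ and $[d,\infty)^2$ are independent up to total variation error $C\exp(-cd^2/t^{4/3})$.*

(P4) *If $B$ is an independent Brownian motion, then $B\diamond\mathcal M_{0,t}$ has Brownian increments and $\mathbf E(B\diamond\mathcal M_{0,t})(0)=0$.*

*Proof.* Work in the units of scale $j$, with $N$ growing fast. By Lemma 3.4, the maximizers in $H(\cdot,s)=L_{s,t}\diamond H(\cdot,t)$ are tight, locally uniformly in the starting point. So $H-H(0,0)$ inherits tightness from $L$.

A joint limit $(\mathcal M,\mathcal H)$ satisfies $\mathcal H(\cdot,s)=\mathcal M_{s,t}\diamond\mathcal H(\cdot,t)$. The increments of $\mathcal H(\cdot,t)$ are independent of $\mathcal M_{s,t}$. By Proposition 6.2 they are Brownian with variance $2\chi\lim w_j/\sigma_j^2$. Tightness forces $w_j/\sigma_j^2$ to be bounded, which gives the lower bound on $\sigma_j$.

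The function $e(t)=\mathbf E[\mathcal H(0,0)-\mathcal H(0,t)]$ is additive in $t$. It is the mean of $\max_y[\mathcal M(0,0;y,t)+\mathcal H(y,t)-\mathcal H(0,t)]$. By (3.1) at larger scales and Lemma 3.3(a), it is $o(t)$. Hence $e(t)=0$.

If the geodesic from $(0,0)$ to $(0,t)$ stays left of $d/2$, so do all geodesics with endpoints left of $0$. The symmetric statement holds at $d$. By (3.2), the two restrictions in (P3) therefore become independent as $d\to\infty$.

Suppose $w_j/\sigma_j^2\to0$ along a sequence of records. Then $\mathcal H$ is constant in space, so $\max_y\mathcal M(x,0;y,1)$ does not depend on $x$. By asymptotic independence it is deterministic, and thus equals $e(1)=0$. This contradicts Lemma 3.2. So $\sigma_j\le C\ell_j^{1/3}$ at records. Between records $\sigma_j$ grows with exponent $1/20$, so the bound holds at every scale.

The normalization of $L_n$ thus differs from the units of the nearest scale by bounded factors. It makes the Brownian variance equal to $2$. Properties (P1)–(P4) follow from Lemma 3.1, the preceding paragraphs, and reflection in time. Shear invariance gives tightness in the other directions. ∎

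## 7. Proofs of Theorems 2.1 and 2.2

### 7.1. Inputs on the directed landscape

The directed landscape satisfies (P1), (P2), and (P4) [DOV, MQR, NQR]. It satisfies (P3) by the argument just given, applied to exponential LPP, using the convergence of geodesics [DV] and their tail bounds [DOV]. We need three further facts.

**Brownian comparison** [Da]. On a fixed interval, the increments of the parabolic Airy process $\mathcal L(0,0;\cdot,1)$ have a bounded density with respect to Brownian motion.

**Time reversal.** Let $\mathbb W$ be the $\sigma$-finite law of a Brownian motion $h$ with $h(0)$ distributed by Lebesgue measure. Under $\mathbb W\otimes\mathbf P$,

$$(h,\ h\diamond\mathcal L_{0,t})\quad\text{and}\quad(-(h\diamond\mathcal L_{0,t}),\ -h)\quad\text{have the same law.}\tag{7.1}$$

Indeed, in stationary TASEP at density $1/2$, local maxima of the height function flip down. In reversed time, local minima flip up, and negating the heights restores the original dynamics. This identity passes to the limit by [MQR, NQR].

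**Characterization** [DZ]. Let $\mathrm{NW}$ be the set of functions that take rational values on a finite nonempty subset of $\mathbb Q$ and equal $-\infty$ elsewhere. Consider random operators $\mathcal K_{s,t}$ on $\mathrm{NW}$, indexed by rational times. Suppose they are independent on disjoint time intervals, commute with adding constants, and satisfy $\mathcal K_{u,t}g\le\mathcal K_{s,t}f$ whenever $g\le\mathcal K_{s,u}f$. If each $\mathcal K_{s,t}f$ has the law of $f\diamond\mathcal L_{s,t}$, then there is a directed landscape for which $\mathcal K_{s,t}f=f\diamond\mathcal L_{s,t}$ for all $f,s,t$.

### 7.2. A thin slab between two barriers

Fix a sufficiently small $\kappa>0$. For small $\epsilon>0$, put

$$d=\epsilon^{2/3-\kappa/2},\qquad\delta=\epsilon^{2/3-\kappa},\qquad\eta=\epsilon^{-\kappa}\sqrt\delta,\qquad R=\epsilon^{-\kappa}.$$

A quantity is *negligible* if it is $O(\exp(-\epsilon^{-c}))$ for some $c>0$. Write $\tilde h=h\diamond\mathcal M_{0,\epsilon}$ and $J=\tilde h-h$.

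**Lemma 7.1.** *Let $l,u$ be continuous on $[-R,R]$, with oscillation at most $\eta/100$ on intervals of length $\delta$. Suppose $u-l\ge\eta$, $l(-R)\le-2R$, and $u(-R)\ge2R$. Up to a negligible error,*

$$(\mathbb W\otimes\mathbf P)\{|h(-R)|\le R,\ \ h\ge l\text{ and }\tilde h\le u\text{ on }[-R,R]\}$$

*is the same for any two fields satisfying* (P1)–(P4).

*Proof.* By (P2), $\|J(y)\|_\psi\le C\epsilon^{1/3}$. Outside a negligible event, $J(y)$ is determined by $\mathcal M_{0,\epsilon}$ and the increments of $h$ within $d/4$ of $y$. This remains true if $h$ has a drift of size $O(d^{-1/2})$. By (P3), such local variables at separation $d$ are independent up to negligible errors. We suppress these errors in Steps 1 and 2.

*Step 1: the offset between the profiles.* Put $Y=\tilde h(y)-h(y-d)$. For real $|\lambda|\le2d^{-1/2}$, tilt the measure by $\exp(\lambda[\tilde h(y)-h(y-2d)])$. The tilted mean of $Y$ is $\partial_\lambda\log\mathbf Ee^{\lambda Y}$. We compute it from

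$$Y=[\tilde h(y)-\tilde h(y-d)]+J(y-d).$$

For the bracket, we may multiply the tilt by the independent factor $\exp(\lambda[h(y-2d)-\tilde h(y-3d)])$. The tilt then involves only $\tilde h$, so (P4) gives mean $2\lambda d$.

Near $y-d$, the tilt simply gives $h$ the drift $2\lambda$. By (P4) and shear invariance, $J(y-d)$ then has mean $\epsilon\lambda^2$. Integrating in $\lambda$,

$$\mathbf Ee^{\lambda Y}=\exp(d\lambda^2+\epsilon\lambda^3/3).\tag{7.2}$$

Both sides are analytic and bounded for complex $|\lambda|\le2d^{-1/2}$. By the two-constants theorem, (7.2) holds with negligible error on the disc $|\lambda|\le d^{-1/2}$.

*Step 2: independence of the offsets.* For $y'\ge y$, put $Y'=h(y'+d)-\tilde h(y')$. By reflection, $-Y'$ has the law of $Y$. Let $\mathcal T$ denote the increments of $\tilde h$ on $[y,y']$, and put

$$U=h(y-d)-\tilde h(y-2d),\qquad U'=\tilde h(y'+2d)-h(y'+d).$$

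By locality, $U$, $(Y,\mathcal T,Y')$, and $U'$ are independent. By (P4), $U+Y$, $\mathcal T$, and $Y'+U'$ are independent Brownian increments. At frequencies of size at most $d^{-1/2}$, the characteristic functions of $U$ and $U'$ are bounded away from zero. Dividing by them shows that the conditional characteristic function of $(Y,Y')$ given $\mathcal T$ is the product of the marginal ones at these frequencies, with negligible error in $L^1$.

Now replace $d$ by $\delta$ in both offsets. This adds independent Gaussian variables of variance $2(\delta-d)$, which make all higher frequencies negligible. By Fourier inversion and (7.2), the law of

$$\big(\tilde h(y)-h(y-\delta),\ \ \mathcal T,\ \ h(y'+\delta)-\tilde h(y')\big)\tag{7.3}$$

does not depend on $\mathcal M$, up to a negligible error in total variation.

*Step 3: observing one profile at a time.* Scan $[-R,R]$ in steps of $\delta$, starting with $h$. While following $h$ at a grid point $x$, observe it on $[x,x+\delta]$ if $h(x)\le(l(x)+u(x))/2$. Otherwise skip this interval and resume with $\tilde h$ at $x+\delta$. While following $\tilde h$, use the same rule with the inequality and the two profiles reversed.

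Outside a negligible event, $|J|$ and the oscillations of both profiles over each step are at most $\eta/100$. An unobserved profile is then strictly on the correct side of its barrier. So the event in the lemma is determined by the observations.

An excursion from $h$ to $\tilde h$ and back is described by (7.3). By (P3) and the Markov property of $h$, it is independent of the earlier observations, up to a negligible error. There are only polynomially many choices of its starting and ending grid points. Coupling successive excursions proves the lemma. ∎

### 7.3. Exchanging slabs

Let $\mathcal M$ satisfy (P1)–(P4), and let $\mathcal L$ be an independent directed landscape. Fix $f,g\in\mathrm{NW}$ and $t>0$. Let $\beta$ be independent of both fields, with a bounded, compactly supported density. Define

$$l_s=f\diamond\mathcal L_{0,s},\qquad u_s=\beta-\mathcal M_{s,t}\diamond g,\qquad I(s)=\mathbf E\,\mathbb W\{l_s\le h\le u_s\}.$$

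**Lemma 7.2.** *The function $I$ is constant on $[0,t]$.*

*Proof.* Integrating over $h(0)$ gives, for a Brownian motion $B$,

$$I(s)=\mathbf E\big(\beta-f\diamond\mathcal L_{0,s}\diamond(-B)-B\diamond\mathcal M_{s,t}\diamond g\big)_+.$$

By (P2), this is continuous on $[0,t]$. It therefore suffices to show that $I(s+\epsilon)-I(s)=o(\epsilon)$, locally uniformly in $s\in(0,t)$.

Put $l=l_s$ and $u=u_{s+\epsilon}$. The composition law and (7.1) give, respectively,

$$I(s)=\mathbf E\,\mathbb W\{h\ge l,\ h\diamond\mathcal M_{s,s+\epsilon}\le u\},$$

$$I(s+\epsilon)=\mathbf E\,\mathbb W\{h\ge l,\ h\diamond\mathcal L_{s,s+\epsilon}\le u\}.$$

In each expression the thin slab is independent of $(l,u)$.

We need the local behavior of the barriers. The function $l$ is a maximum of finitely many rescaled Airy processes, so Brownian comparison applies to it. For $u$, replace $g$ by Brownian motions with drifts $\pm R^2$. Outside a negligible event, their maximizers from $[-2R,2R]$ lie on either side of the support of $g$. By the quadrangle inequality and (P4), the increments of $u$ on $[-2R,2R]$ lie between those of two Brownian motions with drifts $\pm R^2$. These are independent of $l$ and $h$.

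Thus the oscillation bounds of Lemma 7.1 fail with negligible probability. By (P2), the barriers recede parabolically. So the constraints outside $[-R,R]$, and the conditions at $-R$, also contribute negligibly. Lemma 7.1 matches the two expressions on the event $\min_{[-R,R]}(u-l)\ge\eta$.

On the complementary event, up to negligible terms, either expression requires $l\le h\le u+\eta$ on $[-2R,2R]$. There is then a point $x$ of the $\delta$-grid at which $h$, $l$, and $u$ are within $C\eta$ of each other. For fixed $x$, integration over $h(x)$ and $\beta$ contributes a factor $C\eta^2$.

Replace $l$ by the Airy process that attains the maximum at $x$, and $u$ by its Brownian upper bound to the right of $x$. On $[x,x+R^{-4}]$, three independent processes must stay ordered from gaps $O(\eta)$. On $[x-R^{-4},x]$, two of them must do so.

For driftless Brownian motions, these two events are independent. By the reflection principle their probabilities are at most $C(\eta R^2)^3$ and $C\eta R^2$. Brownian comparison, the Cameron–Martin formula, and Hölder's inequality transfer this bound to our processes, at the cost of a factor $\epsilon^{-C\kappa}$. Summing over $x$, the contribution is at most

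$$C\,\frac R\delta\,\eta^2\,\eta^4\,\epsilon^{-C\kappa}\le\epsilon^{4/3-C\kappa}=o(\epsilon),$$

when $\kappa$ is small enough. ∎

### 7.4. Completion of the proofs

*Proof of Theorem 2.1.* Let $\mathcal M$ be a subsequential limit of $L_n$. The value $I(t)$ does not involve $\mathcal M$. By Lemma 7.2, $I(0)$ is therefore unchanged if $\mathcal M$ is replaced by a directed landscape. Let the law of $\beta$ concentrate at a real number $b$. We find that

$$\int\mathbf 1\{h\ge f\}\,\mathbf P\{h\diamond\mathcal M_{0,t}\diamond g\le b\}\,\mathbb W(dh)$$

is finite and equals the same integral with $\mathcal L$, for all $f,g\in\mathrm{NW}$.

The sets $\{h\ge f\}$ are closed under intersection, generate the Borel $\sigma$-field, and exhaust the space. Hence $h\diamond\mathcal M_{0,t}\diamond g$ and $h\diamond\mathcal L_{0,t}\diamond g$ have the same law for $\mathbb W$-almost every $h$.

Given $f\in\mathrm{NW}$, use the support of Brownian motion to choose such functions $h_n$ with the following properties. They have increasingly narrow peaks approximating $f$, are below $-n$ elsewhere on $[-n,n]$, and satisfy $h_n(x)\le|x|$ for $|x|\ge n$. By continuity and (P2), the equality in law passes to $f$.

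Varying $g$ shows that $f\diamond\mathcal M_{0,t}$ has the law of $f\diamond\mathcal L_{0,t}$. By (P1), the operators $\mathcal K_{s,t}f=f\diamond\mathcal M_{s,t}$ satisfy the remaining hypotheses of the characterization. Thus $\mathcal M$ is the directed landscape. Tightness completes the proof. ∎

*Proof of Theorem 2.2.* Existence is Corollary 3.6. The final assertion follows from Propositions 6.2 and 6.3 and shear invariance.

As in the proof of Proposition 6.3, take a joint subsequential limit $(\mathcal L,\mathcal H^{\lambda_1},\dots,\mathcal H^{\lambda_d})$. Each $\mathcal H^\lambda$ satisfies $\mathcal H^\lambda(\cdot,0)=\mathcal L_{0,t}\diamond\mathcal H^\lambda(\cdot,t)$, and its spatial increments are Brownian with drift $2\lambda$. By (P2), a maximizer $y_t(x)$ satisfies $y_t(x)/t\to\lambda$ in probability.

The increment $\mathcal H^\lambda(x,0)-\mathcal H^\lambda(0,0)$ lies between the values of $\mathcal L(x,0;y,t)-\mathcal L(0,0;y,t)$ at $y=y_t(0)$ and at $y=y_t(x)$. Both converge to $\mathcal B^\lambda(x)$. This identifies the joint limit. ∎

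*Proof of Corollary 2.3.* Lemma 3.1 and Proposition 6.3 give uniform exponential moments and confine the endpoint of the geodesic to the line. The two limits are therefore $\mathcal L(0,0;0,1)$ and $\max_y\mathcal L(0,0;y,1)$, which have the stated laws [DOV, Jo].

By (2.4) and (3.1), the rescaled geodesics are asymptotically equicontinuous. Every limit is a geodesic of $\mathcal L$, and that geodesic is a.s. unique [DOV]. ∎
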